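\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\trdeg}{\operatorname{trdeg}}
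\newcommand{\e}{\varepsilon}

\begin{document}

\title[The Fargues--Fontaine curve is $C_1$]{\L ojasiewicz inequality and the $C_1$ property over the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Fargues that the function field of the Fargues--Fontaine curve of a $p$-adic field is $C_1$. We deduce it from a \L ojasiewicz type inequality for polynomial equations on the curve, which is an analogue of the Strong Artin Approximation Theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an algebraically closed field of characteristic $p>0$, complete for a nontrivial nonarchimedean absolute value, and let $E$ be a finite extension of $\Q_p$. Fargues and Fontaine \cite{FF} attach to these data a regular Noetherian scheme $X_{F,E}$ of dimension one. It is not of finite type over a field, yet its divisors and vector bundles behave much like those of the projective line. This paper is about polynomial equations over its function field.

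A field is $C_1$ if every form of degree $d\geq1$ in more than $d$ variables over it has a nontrivial zero. For ordinary curves one has the following result:

\begin{theorem}[Tsen, see \cite{La}]
The function field of a curve over an algebraically closed field is $C_1$.
\end{theorem}

Fargues proved that the Brauer group of $X_{F,E}$ vanishes, and conjectured that its function field is $C_1$ \cite{Fa}. The archimedean counterpart of $X_{F,E}$ is the real conic without real points. For that curve the statement is a case of a conjecture of Lang, of which Beraldo has recently given a proof \cite{Be}. We know of no earlier proof in the $p$-adic case. Our main result is the following:

\begin{theorem}\label{main}
Forms of degrees $d_1,\dots,d_s\geq 1$ in $N>d_1+\dots+d_s$ variables over the function field of $X_{F,E}$ have a nontrivial common zero. In particular this field is $C_1$.
\end{theorem}

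Tsen's proof compares the dimensions of two spaces of sections. On $X_{F,E}$ these spaces are infinite dimensional Banach spaces. They have a finite dimension in the sense of Colmez \cite{Co}, but they are not varieties, and the Nullstellensatz fails in perfectoid geometry \cite{Gl}. So a dimension count will only give approximate solutions, and we need an approximation theorem in the spirit of \cite{Gr,Ar}. An example is the following result:

\begin{theorem}[Rond \cite{Ro}]
Let $k$ be a field of characteristic zero, $f\in k[x,y,z_1,\dots,z_m]^n$, and let $H$ be Elkik's Jacobian ideal of $f$. For every $s$ there is an integer $a$ with the following property. For all $c$, each $\bar z\in k[[x,y]]^m$ with $H(\bar z)\not\subset(x,y)^s$ and $f(\bar z)\in(x,y)^{a(c+1)}$ is congruent modulo $(x,y)^c$ to a zero of $f$.
\end{theorem}

Rond's proof follows Artin \cite{Ar} and has two steps. Division by a Weierstrass polynomial turns the system into one over a base of smaller dimension, with a controlled number of equations. Tougeron's implicit function theorem \cite{To} then gives an exact solution, provided the Jacobian matrix is not too degenerate.

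Two steps of our proof resemble these, with the Witt vectors $W(\cO_F)$ in the role of $k[[x,y]]$. In Section \ref{s:div} we reduce modulo a product of elements of degree one, which plays the part of the Weierstrass polynomial. Unlike in \cite{Ro}, it can be fixed in advance. This leaves finitely many equations over untilts of $F$, which we solve approximately. The condition on the Jacobian matrix becomes the vanishing of an $H^1$. In Section \ref{s:jac} we show that after desingularization this condition \emph{always} holds (Theorem \ref{positive}). This is the main new point. The \L ojasiewicz inequality (Theorem \ref{loj}) and Theorem \ref{main} follow in Section \ref{s:loj}.

Several tools come from elsewhere. The use of ultrapowers for strong approximation goes back to \cite{BDLD}. Lemma \ref{newton} is an elementary relative of the Jacobian criterion of Fargues and Scholze \cite[\S IV.4]{FS}. The proof of Theorem \ref{positive} adapts Miyaoka's construction of foliations from Harder--Narasimhan filtrations \cite{Mi}, and the algebraicity arguments of Bogomolov--McQuillan \cite{BM} and Bost \cite{Bo}.

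\section{Notations}

Until the proof of Theorem \ref{main} we take $E=\Q_p$. Let $\m_F$ be the maximal ideal of $\cO_F$ and $0\ne\varpi\in\m_F$. Let $B$ be the completion of $W(\cO_F)[1/p,1/[\varpi]]$ for the norms $|\sum[a_k]p^k|_\rho=\max_k|a_k|\rho^k$, $0<\rho<1$. We put
$$\|\cdot\|:=|\cdot|_{1/p},\qquad P_n:=B^{\varphi=p^n},\qquad P:=\bigoplus_{n\geq0}P_n,\qquad X:=\operatorname{Proj}P,$$
and we write $K$ for the function field of $X$. The norm $\|\cdot\|$ is ultrametric and multiplicative, and each $P_n$ is a $\Q_p$-Banach space for it. Tuples carry the maximum norm. We use the following facts from \cite{FF} (see also \cite[Chapter II]{FS}).

\begin{enumerate}
\item[(F1)] The scheme $X$ is integral, regular, Noetherian and of dimension one. The bundle $\cO(1)$ is ample and generates $\operatorname{Pic}X$. We have $H^0(X,\cO(n))=P_n$ and $P_0=\Q_p$. A nonzero element of $P_n$ has $n$ zeros, counted with multiplicity. There are infinitely many closed points, and each is the zero of an element of $P_1$.

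\item[(F2)] The residue field $C_x$ of a closed point $x$ is an untilt of $F$ of characteristic zero, normed by $|u^\sharp|=|u|$. There is a continuous homomorphism $\theta_x:B\to C_x$ with $\theta_x([u])=u^\sharp$ and $\theta_x(P_1)=C_x$. An element of $P_n$ vanishes at $x$ if and only if $\theta_x$ kills it.

\item[(F3)] The map $\mathbf L(u):=\sum_{k\in\Z}[u^{p^{-k}}]p^k$ is a bijection $\m_F\to P_1$. It is additive for a Lubin--Tate group law on $\m_F$. Hence
$$\|\mathbf L(u)-\mathbf L(u')\|=\ell(|u-u'|),\qquad \ell(r):=\max_{k\in\Z}p^{-k}r^{p^{-k}},$$
and $\ell$ is an increasing homeomorphism $[0,1)\to[0,\infty)$.

\item[(F4)] Every vector bundle is a direct sum of stable bundles $\cO(\lambda)$, $\lambda\in\Q$. The bundle $\cO(\lambda)\otimes\cO(\mu)$ is semistable of slope $\lambda+\mu$. We have $H^0(\cO(\lambda))=0$ if and only if $\lambda<0$, and $H^1(\cO(\lambda))=0$ for $\lambda\geq0$.
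\end{enumerate}

For a vector bundle $T$ we write $T^+$ for the largest subbundle whose slopes are all positive. The slopes of $T/T^+$ are $\leq0$.

For $\mathbf n=(n_1,\dots,n_N)$ put $P_{\mathbf n}:=\prod_iP_{n_i}$. A \emph{polynomial map} $f:P_{\mathbf n}\to P_{\mathbf m}$ is a tuple of polynomials $f_j\in P[Z_1,\dots,Z_N]$, with $f_j$ homogeneous of degree $m_j$ when $Z_i$ is given the degree $n_i$.

If $F'\supset F$ is a complete algebraically closed extension, we write $P'$, $X'$, $K'$ for the corresponding objects. The inclusion $P\subset P'$ gives a dominant morphism $X'\to X$, under which $\cO(\lambda)$ pulls back to $\cO(\lambda)$. By (F1), a closed point of $X$ pulls back to a single reduced point.

\begin{lemma}\label{lagrange}
Let $n\geq1$, let $t_1,\dots,t_n\in P_1$ have distinct zeros $x_1,\dots,x_n$, and put $s_i:=\prod_{j\neq i}t_j$. The map
$$\Lambda:P_1^n\to P_n,\qquad (a_i)\mapsto\sum_ia_is_i,$$
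is surjective, hence open, and its kernel has finite dimension over $\Q_p$.
\end{lemma}

\begin{proof}
Given $w\in P_n$, (F2) provides $a$ such that $w-\Lambda(a)$ vanishes at all the $x_i$. This difference lies in $\Q_pt_1\cdots t_n$, which is contained in the image of $\Lambda$. If $\Lambda(a)=0$, then $a_i$ vanishes at $x_i$, so $a_i\in\Q_pt_i$.
\end{proof}

We apply $\Lambda$ and $\mathbf L$ to tuples componentwise. Fix a nonprincipal ultrafilter $\cU$ on $\N$. The \emph{ultrapower} $V_\cU$ of a Banach space $V$ is the space of bounded sequences modulo those with $\lim_\cU\|v_k\|=0$. The field $F_\cU$ is a complete algebraically closed extension of $F$.

\begin{lemma}\label{ultra}
For $F'=F_\cU$ there is an isometric isomorphism of graded $P$-algebras $P'\simeq\bigoplus_n(P_n)_\cU$.
\end{lemma}

\begin{proof}
The map $\cO_F^\N\to\cO_{F'}$ induces $W(\cO_F)^\N\to W(\cO_{F'})$. Teichm\"uller expansions show that the image of $(w_k)$ has norm $\lim_\cU\|w_k\|$. Let $\widehat B$, $\widehat B'$ be the completions of $B$, $B'$ for $\|\cdot\|$. Inverting $p$ and completing, we get an isometric isomorphism between a closed subring of $\widehat B'$ and a closed subring of $\widehat B_\cU$.

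Every $u\in\m_{F'}$ is the class of a sequence $(u_k)$ with $\sup|u_k|<1$. The series $\mathbf L(u_k)$ converge uniformly in $k$, so our isomorphism sends $\mathbf L(u)$ to $(\mathbf L(u_k))_k$. By (F3) it identifies $P_1'$ with $(P_1)_\cU$. By Lemma \ref{lagrange} we have $P'_n=\sum_iP_1's_i$ and, since $\Lambda$ is open, $(P_n)_\cU=\sum_i(P_1)_\cU s_i$. The case $n=0$ follows from the local compactness of $\Q_p$.
\end{proof}

\section{Reduction modulo a divisor}\label{s:div}

The first lemma says that a section of degree $D$ is controlled by its remainder modulo a divisor of degree $D+1$.

\begin{lemma}\label{remainder}
Let $D\geq1$, let $x_0,\dots,x_D$ be distinct closed points, and let $(w_k)$ be a bounded sequence in $P_D$. If $\theta_{x_i}(w_k)\to0$ for all $i$, then $w_k\to0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lagrange} to $x_1,\dots,x_D$ and write $w_k=\sum_ia_{ik}s_i$. Then $\theta_{x_i}(a_{ik})\to0$. The map $\theta_{x_i}:P_1\to C_{x_i}$ is open with kernel $\Q_pt_i$, so the distance from $a_{ik}$ to $\Q_pt_i$ tends to $0$. Thus $w_k-c_kt_1\cdots t_D\to0$ for some $c_k\in\Q_p$. Evaluating at $x_0$ gives $c_k\to0$.
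\end{proof}

The remainders lie in different untilts. The next lemma is a form of Krull's principal ideal theorem for such equations.

\begin{lemma}\label{krull}
Let $r\in|F^\times|$ and $m<M$. For $1\leq j\leq m$, let $C_j$ be an untilt of $F$, and let $G_j$ be a series in $T_1^{1/p^\infty},\dots,T_M^{1/p^\infty}$ over $C_j$, convergent on the closed polydisc of radius $r$, with $G_j(0)=0$. For every $\eta>0$ there is $u\in F^M$ such that $\max_i|u_i|=r$ and $|G_j(u^\sharp)|\leq\eta$ for all $j$.
\end{lemma}

\begin{proof}
The ring of these series is a perfectoid algebra, whose tilt is the same ring over $F$. By Scholze's approximation lemma \cite[Corollary 6.7]{Sc}, there is an element $g_j$ of the tilt such that, for all $u\in F^M$ in the polydisc,
$$|G_j(u^\sharp)|\leq\eta\iff|g_j(u)|\leq\eta .$$
This property survives if we change $g_j$ by an element of norm $\leq\eta$. So we may assume that $g_j(0)=0$ and that the $g_j$ are polynomials in $v_i:=T_i^{1/p^k}$ for some $k$.

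Since $m<M$, the common zero set of the $g_j$ in $\mathbb A^M_F$ contains an irreducible curve through the origin. The Berkovich analytification of this curve is connected, and $\max|v_i|$ is unbounded on it. Hence the locus $\max|v_i|=r^{1/p^k}$ on the curve is not empty. It is a finite union of strictly affinoid domains, so it contains an $F$-point.
\end{proof}

\begin{proposition}\label{approx}
Let $f=(f_1,\dots,f_s)$ be forms of degrees $d_j\geq1$ in $N>\sum d_j$ variables, with coefficients in $P_e$. There exist $n\geq1$ and a bounded sequence $(z_k)$ in $P_n^N$ such that $\inf_k\|z_k\|>0$ and $f(z_k)\to0$.
\end{proposition}

\begin{proof}
Choose $n$ such that $m:=\sum_j(d_jn+e+1)<M:=Nn$. For $u\in\m_F^M$ put $z(u):=\Lambda(\mathbf L(u))\in P_n^N$.

The kernel $H$ of $\Lambda:P_1^M\to P_n^N$ has finite dimension, so the norms of its nonzero elements form a discrete subset of $(0,\infty)$. Choose $r\in|F^\times|$, $r<1$, such that $\ell(r)$ is not in this subset. If $\max|u_i|=r$, then $\|\mathbf L(u)\|=\ell(r)$ and $\|\mathbf L(u)-h\|\geq\ell(r)$ for all $h\in H$. As $\Lambda$ is continuous and open, $\|z(u)\|$ is bounded above and below by positive constants on this sphere.

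For each $j$ choose $d_jn+e+1$ distinct closed points. For such a point $x$ we have $\theta_x(\mathbf L(u_i))=\sum_kp^k(u_i^{p^{-k}})^\sharp$. Hence $\theta_x(f_j(z(u)))=G_{j,x}(u^\sharp)$ for a series $G_{j,x}$ over $C_x$ as in Lemma \ref{krull}. There are $m<M$ of these series. Lemma \ref{krull}, with $\eta=1/k$, gives a sequence $u^{(k)}$ on the sphere along which they all tend to $0$. Put $z_k:=z(u^{(k)})$. Then $f_j(z_k)\to0$ by Lemma \ref{remainder}.
\end{proof}

\section{Jacobian matrix}\label{s:jac}

In this section $F'\supset F$ is any complete algebraically closed extension.

\begin{definition}
A \emph{model} is an integral regular scheme $\cY$, projective over $X$, together with a dominant $X$-morphism $z:X'\to\cY$. Its function field $L$ is then a finitely generated extension of $K$ inside $K'$. Morphisms of models are required to commute with the maps $z$.
\end{definition}

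The scheme $X$ is excellent of characteristic zero, so projective resolutions of singularities exist \cite{Hi,Te}. Given an $X$-morphism from $X'$ to a projective $X$-scheme, a resolution of the closure of its image is therefore a model. In particular every finitely generated $L\subset K'$ over $K$ has models, and any two are dominated by a third. Given finitely many $g\in L$, we can choose the model so that each $g$ is a morphism to $\PP^1$. For $x\in X'$ we then have $g\in\cO_{\cY,z(x)}$ as soon as $g\in\cO_{X',x}$.

The morphism $\cY\to X$ is smooth along $z(X')$. Indeed it is flat, all residue fields have characteristic zero, and the generic fibre is regular. If $x\in X'$ lies over a closed point with uniformizer $t$, then $t$ is a uniformizer at $x$. So $t\notin\m_{z(x)}^2$, and the fibre is regular at $z(x)$.

Thus we have dual vector bundles on $X'$,
$$T_\cY:=z^*T_{\cY/X},\qquad\Omega_\cY:=z^*\Omega_{\cY/X},$$
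with generic fibres $\Der_K(L,K')$ and $\Omega_{L/K}\otimes_LK'\subset\Omega_{K'/K}$.

\begin{theorem}\label{positive}
For every model $\cY$, all the slopes of $T_\cY$ are positive.
\end{theorem}

We first relate $T_\cY$ to a Jacobian matrix. Let $\V$ be the total space of $\bigoplus_i\cO(n_i)$ over $X$, and $\overline\V$ its projective completion. The case $\V=X$ is allowed. Suppose that we have an $X$-morphism $\cY\to\overline\V$ which sends $z$ to a section $b\in P'_{\mathbf n}$ of $\V$.

\begin{lemma}\label{coordinates}
There exist $a\in(P'_n)^N$, a polynomial map $g$ over $P$ vanishing at $c:=(b,a)$, and a matrix $S$ of homogeneous polynomials over $P$ with $Sg=0$, such that the following hold.
\begin{enumerate}
\item[(i)] The field $L$ is generated over $K$ by the ratios of the $a_i$.
\item[(ii)] If a polynomial map over $P$ vanishes at $b$, it vanishes at $\tilde b$ for every zero $(\tilde b,\tilde a)$ of $g$.
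\item[(iii)] Let $J$ be the Jacobian matrix of $g$. View $J(c)$ and $S(c)$ as maps of vector bundles on $X'$. Then $\operatorname{im}J(c)=\ker S(c)$, and $\cK:=\ker J(c)$ is an extension of $T_\cY$ by $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $\cY$ in $\PP^{N-1}_X$. By (F1), $z$ is given by a tuple $a\in(P'_n)^N$ without common zero, whence (i). In the total space of $\bigoplus_i\cO(n_i)\oplus\cO(n)^N$, let $\cV$ be the reduced closure of the set of $(\beta,\alpha)$ such that $\alpha\ne0$ and $(\beta,[\alpha])$ lies in the image of $\cY\hookrightarrow\overline\V\times_X\PP_X^{N-1}$. Along $c$, the scheme $\cV$ is a $\mathbb G_m$-torsor over an open subset of $\cY$. So it is smooth over $X$ there, and $c^*T_{\cV/X}$ is an extension of $T_\cY$ by $\cO$.

Since $\cO(1)$ is ample, we can choose $g$ generating the ideal sheaf of $\cV$, and $S$ whose rows generate the sheaf of relations between the $g_j$. Then (ii) holds because $z$ is dominant. The transpose of $S$ presents the conormal sheaf, which is locally free along $c$. Thus $\ker S(c)$ is the pullback of the normal bundle. By smoothness $J(c)$ maps onto it, with kernel $c^*T_{\cV/X}$.
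\end{proof}

The next lemma treats the case opposite to Theorem \ref{positive}.

\begin{lemma}\label{rigid}
If $T_\cY^+=0$, then the function field of $\cY$ is $K$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{coordinates} with $\V=X$. It suffices to show that $a\in P_n^N$. This is clear if $n=0$, so let $n\geq1$.

We claim that the zeros of $g$ in a small neighbourhood of $a$ in $(P_n')^N$ form a precompact set. The slopes of $\cK$ are $\leq0$. Hence $H:=H^0(X',\cK)$, which is the kernel of $J(a)$ on $(P'_n)^N$, has finite dimension and does not grow under extension of $F'$. Let $H_1$ be a closed complement of $H$. Then $J(a)$ is bounded below on $H_1$. Otherwise Lemma \ref{ultra}, applied to $F'$, would give a nonzero element of $(H_1)_\cU$ in its kernel over $F'_\cU$. If $a_1,a_2$ are zeros of $g$ within $\e$ of $a$, then
$$\|J(a)(a_1-a_2)\|=O(\e\|a_1-a_2\|).$$
For small $\e$, the projection to $H$ is therefore bi-Lipschitz on these zeros. The claim follows.

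Write $a=\Lambda(\mathbf L(u))$ with $u\in\m_{F'}^M$, where $\Lambda$ is defined over $F$. Suppose that $u\notin F^M$. Let $F_j$ be the smallest complete algebraically closed subfield containing $F,u_1,\dots,u_j$. Take the largest $j$ with $u_j\notin F_{j-1}$, so that $u\in F_j^M$.

For $\gamma\in F$ with $|\gamma|<d(u_j,F_{j-1})$, the substitution $u_j\mapsto u_j+\gamma$ preserves $|u_j-\alpha|$ for all $\alpha\in F_{j-1}$. So it is an isometry of $F_{j-1}(u_j)$. It extends to an isometric automorphism $\tau_\gamma$ of the completed perfection $F^\circ$ of this field, and $\tau_\gamma$ tends to the identity pointwise as $\gamma\to0$.

Given $\delta>0$, approximate all the $u_l$ within $\delta$ by elements of a finite extension $F^\circ(\beta)$. The transform by $\tau_\gamma$ of the minimal polynomial of $\beta$ has a root $\beta_\gamma$ which tends to $\beta$ as $\gamma\to0$. Extend $\tau_\gamma$ by $\beta\mapsto\beta_\gamma$, and then to an isometric automorphism $\sigma_\gamma$ of $F_j$. There is $r_0\in|F^\times|$ such that $|\sigma_\gamma u_l-u_l|\leq\delta$ for all $l$ whenever $|\gamma|\leq r_0$.

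The elements $\Lambda(\mathbf L(\sigma_\gamma u))$, $|\gamma|\leq r_0$, are zeros of $g$, since $\sigma_\gamma$ fixes $P$. For small $\delta$ they are close to $a$, so they form a precompact set. The set of the $\mathbf L(\sigma_\gamma u)$ is bounded, so it is precompact too by Lemma \ref{lagrange}. But its $j$-th coordinates $\mathbf L(u_j+\gamma)$ are at mutual distances $\ell(|\gamma-\gamma'|)$. The ball $|\gamma|\leq r_0$ contains infinitely many points at mutual distance $r_0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
A morphism of models $\cY_1\to\cY$ induces a generically surjective map $T_{\cY_1}\to T_\cY$, which sends $T_{\cY_1}^+$ into $T_\cY^+$. So it suffices to prove the theorem for some model dominating $\cY$.

\medskip
\emph{Step 1: choice of the model.} Call $\cY_1\to\cY$ \emph{admissible} if the induced map $H^0(T_{\cY_1})\to H^0(T_\cY)$ is injective. This property is stable under composition. For an admissible morphism, the kernel of $T^+_{\cY_1}\to T^+_\cY$ has no sections, so it is zero or of negative degree. The cokernel is a quotient of $T_\cY^+$, so it is zero or of positive degree. Hence $\deg T^+_{\cY_1}\leq\deg T^+_\cY$, with equality only if the map is an isomorphism.

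Choose an admissible $\cY_0\to\cY$ with $\deg T^+_{\cY_0}$ minimal. Put $\cF:=T^+_{\cY_0}$, and let $r$ be its rank. Every admissible $\cY_1\to\cY_0$ induces an isomorphism $T^+_{\cY_1}\simeq\cF$.

\medskip
\emph{Step 2: prolongation.} We construct a tower of admissible morphisms $\cY_{i+1}\to\cY_i$. Write $z_i$, $L_i$, $T_i$, $\Omega_i$ for the objects attached to $\cY_i$. The surjection $\Omega_i\to(T_i^+)^\vee$ lifts $z_i$ to the Grassmannian of rank $r$ quotients of $\Omega_{\cY_i/X}$. Let $\cY_{i+1}$ be a resolution of the closure of the image of this lift. Thus $L_{i+1}$ is the field of definition over $L_i$ of the generic fibre of $T_i^+$ in $\Der_K(L_i,K')$.

The bundle $T_{i+1}$ injects into the pullback of the tangent bundle of the Grassmannian. So the kernel of $T_{i+1}\to T_i$ injects into $\mathcal Hom(T_i^+,T_i/T_i^+)$, whose slopes are negative. Hence $\cY_{i+1}\to\cY_i$ is admissible, and all the $T_i^+$ are identified with $\cF$. The generic fibre of $\cF$ is thereby an $r$-dimensional space of $K$-derivations from $L_\infty:=\bigcup_iL_i$ to $K'$.

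Let $x\in X'$ be a closed point and $A_x:=\bigcup_i\cO_{\cY_i,z_i(x)}\subset\cO_{X',x}$. Choose $y_1,\dots,y_r\in\cO_{\cY_0,z_0(x)}$ whose differentials form a basis of $\cF_x^\vee$, and let $\partial_1,\dots,\partial_r$ be the dual basis of $\cF_x$. The $dy_a$ form a basis, near $z_{i+1}(x)$, of the universal quotient of $\Omega_{\cY_i/X}$. For $g\in\cO_{\cY_i,z_i(x)}$, the coordinates of $dg$ in this basis are the $\partial_ag$, so they belong to $\cO_{\cY_{i+1},z_{i+1}(x)}$. Therefore $\partial_a(A_x)\subset A_x$.

In particular the $\partial_a$ are derivations of $L_\infty$. Their span over $L_\infty$ does not depend on $x$ or on the $y_a$. Modulo this span the Lie bracket is $L_\infty$-bilinear, so it defines a rational map $\bigwedge^2\cF\dashrightarrow T_i/T_i^+$. This map is regular at every $x$, since $[\partial_a,\partial_b]$ preserves $A_x$. It is zero, because the source has positive slopes and the target has slopes $\leq0$. Thus $[\partial_a,\partial_b]$ restricts on each $L_i$ to a $K'$-linear combination of $\partial_1,\dots,\partial_r$. It kills $y_1,\dots,y_r$, so $[\partial_a,\partial_b]=0$.

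\medskip
\emph{Step 3: the leaves are algebraic.} Let $M\subset L_\infty$ be the field of constants of the $\partial_a$. We claim that $\trdeg(L_0M/M)\leq r$. This is clear if $r=0$. Otherwise let $\lambda>0$ be the smallest slope of $\cF$, and let $w_1,\dots,w_s\in L_0$ be algebraically independent over $M$.

For each closed point $x$ choose $g_x\ne0$ in $\cO_{\cY_0,z_0(x)}$ such that all the $g_xw_j$ lie in this ring, with $g_x=1$ for almost all $x$. Put $D:=\sum_xv_x(g_x)\,x$. Let $\mu_1,\dots,\mu_\nu$ be the monomials of degree $\leq m$ in the $w_j$, so that $\nu=\binom{m+s}{s}$. Let $\cE_j\subset\cO_{X'}^\nu$ be the subbundle with generic fibre
$$\Big\{c\in K'^\nu\ :\ \sum_lc_l\,\partial^\alpha\mu_l=0\ \text{ for all }|\alpha|<j\Big\}.$$
It does not depend on the choice of the $\partial_a$.

We have $\cE_j=0$ for large $j$. Otherwise there would be a nonzero $c$ satisfying the equations for all $\alpha$, and we could take it in $L_\infty^\nu$, with minimal support and one entry equal to $1$. Differentiating shows that $\partial_ac$ satisfies the same equations, with a smaller support. So $c\in M^\nu$, which contradicts the linear independence of the $\mu_l$ over $M$.

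For $c\in\cE_j$, the numbers $\sum_lc_l\partial^\alpha\mu_l$ with $|\alpha|=j$ define a symmetric $j$-linear form on the generic fibre of $\cF$. By Leibniz' rule this form is independent of the choice of the $\partial_a$, and
$$g_x^m\sum_lc_l\,\partial^\alpha\mu_l=\sum_lc_l\,\partial^\alpha(g_x^m\mu_l).$$
The right side is regular at $x$ when $c$ is, since $g_x^m\mu_l\in A_x$. We get an injection
$$\cE_j/\cE_{j+1}\hookrightarrow(\Sym^j\cF)^\vee(mD),$$
and the slopes of the target are at most $m\deg D-j\lambda$. Let $r_j$ be the rank of $\cE_j/\cE_{j+1}$. Then $\sum r_j=\nu$ and
$$0=\deg\cO_{X'}^\nu\leq\sum_jr_j(m\deg D-j\lambda).$$
Hence the indices $j\leq j_0:=\lfloor2m\deg D/\lambda\rfloor$ carry at least half of the total rank, and
$$\frac12\binom{m+s}{s}\leq\sum_{j\leq j_0}r_j\leq\binom{j_0+r}{r}=O(m^r).$$
Letting $m\to\infty$ gives $s\leq r$, as claimed.

Choose a finitely generated extension $M_0$ of $K$ in $M$ such that $L':=L_0M_0$ has transcendence degree $\leq r$ over $M_0$. The generic fibre of $\cF$ injects into $\Der_{M_0}(L',K')$, so it maps onto this space. The latter has a basis of derivations with values in $L'$. So if $L_i\subset L'$, the generic fibre of $T_i^+$ is defined over $L'$, and $L_{i+1}\subset L'$. Therefore $L_i=L'$ for large $i$. Fix such an $i$. The bundle
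$$\cN:=(T_i/T_i^+)^\vee\subset\Omega_i$$
has generic fibre $\Omega_{M_0/K}\otimes K'$. It remains to prove that $M_0=K$, for then $T_i=T_i^+$.

\medskip
\emph{Step 4: the constants lie in $K$.} Let $\cZ_0$ be a model of $M_0$. The set $\Sigma$ of closed points $x\in X'$ with $\cN_x\not\subset\Omega_{\cZ_0,x}$ is finite.

We use the following remark. Let $x$ be a closed point, let $M_0\subset M_1\subset K'$, and put $R:=M_1\cap\cO_{X',x}$. Suppose that $R$ is a field or contains a uniformizer of $\cO_{X',x}$. Then $R\to\cO_{X',x}$ is regular, hence a filtered colimit of smooth maps by the theorem of N\'eron and Popescu \cite{Po}. So $\Omega_{\cO_{X',x}/R}$ is torsion free. An element of $\cN_x$ comes from $\Omega_{X'/X,x}$ and vanishes in $\Omega_{K'/M_1}$. It therefore comes from $\Omega_{R/X}\otimes_R\cO_{X',x}$.

If $M_1$ is finitely generated over $K$, then $R$ is the union of the local rings at $x$ of the models of $M_1$. So $\cN_x\subset\Omega_{\cZ,x}$ for all sufficiently high models $\cZ$ of $M_1$. If $v_x$ is trivial on $M_0$ we can take $M_1=M_0$, and then $R$ is the local ring of $\cZ_0$ at $x$. Hence $v_x$ is nontrivial on $M_0$ for every $x\in\Sigma$.

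Choose $t\in P_1$ whose zero on $X'$ is not in $\Sigma$. For $x\in\Sigma$ choose $t_x\in P_1'$ vanishing at $x$. Put $h_x:=t_x/t$ and $M_1:=M_0(h_x:x\in\Sigma)$. By the remark, there is a model $\cZ$ of $M_1$ dominating $\cZ_0$ with $\cN\subset\Omega_\cZ$. The dual map $T_\cZ\to T_i/T_i^+$ kills $T_\cZ^+$. In other words, the derivations in $T_\cZ^+$ kill $M_0$.

Let $h=h_x$. For every closed point $y\in X'$ there are $e\geq1$ and $g\in M_0^\times$ such that $h^e/g$ is a unit at $y$. Indeed, at $x$ we take any $g\in M_0^\times$ vanishing at $x$. At the zero of $t$ we take $g=t_1/t$, with $t_1\in P_1$ not proportional to $t$. Elsewhere we take $g=1$.

We may choose $\cZ$ so that these finitely many functions $h^e/g$ are morphisms to $\PP^1$. Then $d\log(h^e/g)\in\Omega_{\cZ,y}$, and this form coincides with $e\,d\log h$ on $T_\cZ^+$. So $d\log h$ defines a morphism $T_\cZ^+\to\cO_{X'}$, which must be zero. Thus $T_\cZ^+$ kills all of $M_1$, which means that $T_\cZ^+=0$. By Lemma \ref{rigid}, $M_1=K$.
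\end{proof}

\section{\L ojasiewicz inequality and the $C_1$ property}\label{s:loj}

We can now state the approximation theorem.

\begin{theorem}\label{loj}
Let $f:P_{\mathbf n}\to P_{\mathbf m}$ be a polynomial map and let $\rho>0$. For every $\e>0$ there is $\eta>0$ with the following property. If $\bar z\in P_{\mathbf n}$ satisfies $\|\bar z\|\leq\rho$ and $\|f(\bar z)\|\leq\eta$, then there is $\tilde z\in P_{\mathbf n}$ such that
$$f(\tilde z)=0\quad\text{and}\quad\|\tilde z-\bar z\|\leq\e .$$
\end{theorem}

\begin{rmk}
Equivalently, $\|f(\bar z)\|\geq\gamma\big(d(\bar z,f^{-1}(0))\big)$ for $\|\bar z\|\leq\rho$, where $\gamma$ is a nondecreasing function which is positive on $(0,\infty]$. No assumption is made on the position of $\bar z$ with respect to the singular locus. On the other hand, in contrast with \cite{Ro}, the proof gives no estimate of $\gamma$.
\end{rmk}

\begin{rmk}
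Section \ref{s:jac} uses characteristic zero in an essential way. We make no claim about the curve attached to a local field $E$ of positive characteristic.
\end{rmk}

The proof uses the following version of the implicit function theorem.

\begin{lemma}\label{newton}
Let $F'=F_\cU$. Let $g$ be a polynomial map over $P$ with Jacobian matrix $J$, and let $S$ be a matrix of homogeneous polynomials over $P$ with $Sg=0$. Let $c$ be a zero of $g$ over $P'$, represented by a bounded sequence $(c_k)$. Assume that $\operatorname{im}J(c)=\ker S(c)$ on global sections over $X'$. Then for $\cU$-almost all $k$ there is a zero $\tilde c_k$ of $g$ over $P$, and $\lim_\cU\|\tilde c_k-c_k\|=0$.
\end{lemma}

\begin{proof}
By the open mapping theorem there is $C>0$ such that every nonzero $e\in\ker S(c)$ is of the form $J(c)w$ with $\|w\|<C\|e\|$. Put $\rho_k:=C\|g(c_k)\|$, so that $\lim_\cU\rho_k=0$.

We claim that the following holds over $P$ for almost all $k$: whenever $\|\zeta-c_k\|\leq\rho_k$ and $S(\zeta)e=0$, there is $w$ with
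$$\|w\|\leq C\|e\|\quad\text{and}\quad\|J(\zeta)w-e\|\leq\tfrac12\|e\|.$$
Otherwise choose counterexamples $(\zeta_k,e_k)$ with $1\leq\|e_k\|\leq p$. By Lemma \ref{ultra}, $(\zeta_k)$ represents $c$, and $(e_k)$ represents a nonzero $e\in\ker S(c)$. Write $e=J(c)w$ as above and represent $w$ by $(w_k)$. Then $w_k$ satisfies both inequalities for almost all $k$, a contradiction.

Now let $\|\zeta-c_k\|\leq\rho_k$ and $\|g(\zeta)\|\leq\|g(c_k)\|$. The claim applies to $e=g(\zeta)$, since $Sg=0$. For a constant $C'$ independent of $k$, Taylor's formula gives
$$\|g(\zeta-w)\|\leq\max\big(\tfrac12\|e\|,\,C'\|w\|^2\big).$$
For almost all $k$ this is at most $\frac12\|e\|$, because $\|w\|\leq C\|e\|\leq\rho_k$. Moreover $\zeta-w$ stays in the ball of radius $\rho_k$ around $c_k$. Starting from $c_k$ and iterating, we get a sequence converging to a zero of $g$ in this ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loj}]
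Suppose that the statement fails. Then there is a bounded sequence $(b_k)$ in $P_{\mathbf n}$ such that $f(b_k)\to0$ and no zero of $f$ lies within $\e$ of any $b_k$. Let $F'=F_\cU$. By Lemma \ref{ultra}, $(b_k)$ represents a zero $b\in P'_{\mathbf n}$ of $f$, which we view as a morphism $X'\to\V\subset\overline\V$.

Let $\cY$ be a resolution of the closure of its image, and take $g$, $S$ and $c=(b,a)$ as in Lemma \ref{coordinates}. By Theorem \ref{positive} and (F4) we have $H^1(T_\cY)=H^1(\cO_{X'})=0$, hence $H^1(\cK)=0$. So the equality $\operatorname{im}J(c)=\ker S(c)$ also holds on global sections. Lemma \ref{newton} provides zeros $(\tilde b_k,\tilde a_k)$ of $g$ over $P$ with $\lim_\cU\|\tilde b_k-b_k\|=0$. By Lemma \ref{coordinates} (ii) we have $f(\tilde b_k)=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $E=\Q_p$. After clearing denominators, the coefficients of the forms lie in some $P_e$. Proposition \ref{approx} gives a bounded sequence $(z_k)$ in $P_n^N$ with $f(z_k)\to0$ and $\|z_k\|\geq\delta>0$. Apply Theorem \ref{loj} with $\e=\delta/2$. For large $k$ there is an exact zero $\tilde z\in P_n^N$ within $\delta/2$ of $z_k$, so $\tilde z\ne0$. Dividing by a nonzero element of $P_n$ gives a nontrivial zero in $K^N$.

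In general $X_{F,E}=X\otimes_{\Q_p}E$ by \cite{FF}, so its function field is an extension of $K$ of finite degree $q$. In a basis over $K$, the system becomes a system of forms over $K$ in $qN$ variables, whose degrees add up to $q\sum d_j<qN$. The first case applies.
\end{proof}

We end with some consequences.

\begin{corollary}
Let $K_E$ be the function field of $X_{F,E}$.
\begin{enumerate}
\item[(i)] Every finite extension of $K_E$ has trivial Brauer group, and $K_E$ has cohomological dimension at most one.
\item[(ii)] Every extension of $K_E$ of transcendence degree $i$ is $C_{i+1}$.
\item[(iii)] Let $V\subset\PP^{N-1}_E$ be defined by forms whose degrees add up to less than $N$. Then there is an $E$-morphism $X_{F,E}\to V$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertions (i) and (ii) hold for every $C_1$ field, see \cite[Chapter II, \S\S3 and 4]{Se}. In (iii), Theorem \ref{main} gives a $K_E$-point of $V$. It extends to $X_{F,E}$ by the valuative criterion of properness.
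\end{proof}

\end{document}
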